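\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\def\R{\mathbb R}
\def\M{\mathrm M}
\def\A{\mathrm A}
\def\Po{\mathrm P}
\def\Hi{\mathrm H}
\def\Q{\mathcal Q}
\def\cP{\mathcal P}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\eps{\varepsilon}
\def\ind{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}

\begin{document}

\title[Sharp bounds along algebraic curves]{Sharp bounds for directional maximal functions along algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 42B25. Secondary: 13D40, 42B20, 52C35}
\keywords{Directional maximal operators, algebraic curves, Hilbert function, logarithmic Gauss map}

\begin{abstract}
We find the order of magnitude of the largest $L^2$ norm of the maximal operator over segments in $N$ directions on a real algebraic curve of degree $D$ in $\R^n$, $n\geq3$. Up to constants depending only on $n$, it is $D^{1/2}\log\bigl(2N/D^{\frac{n-1}{n-2}}\bigr)$ when $D\leq N^{\frac{n-2}{n-1}}$, and $N^{\frac{n-2}{2(n-1)}}$ otherwise. This improves the bound $D^{C_n}\exp(c_n\sqrt{\log N})$ of Di Plinio and Parissis to one that is optimal in both parameters at once. The upper bound comes from an estimate, valid for every finite set of directions, in terms of the Hilbert function of the set. The same estimate gives the exact order for varieties of any dimension and for maximally truncated directional Hilbert transforms. A separate argument gives weak type $(2,2)$ and $L^p$ bounds, $p>2$, along algebraic curves, which are optimal in $N$ up to a power of $\log\log N$.
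\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the operator
\[
\M_Vf(x)\coloneqq\sup_{\substack{v\in V\\ r>0}}\frac1{2r}\int_{-r}^r|f(x-tv)|\,\d t,\qquad x\in\R^n,
\]
where $V\subset\R^n\setminus\{0\}$ is a finite subset of an algebraic curve. The question is how its $L^2$ norm depends on the number of directions and on the degree of the curve. We determine the joint dependence, up to a factor that depends only on $n$.

The dimension and degree of a real algebraic set are those of its complex Zariski closure. The degree is summed over all irreducible components, isolated points included. Put
\[
\Q_m(D,N)\coloneqq\sup_Z\ \sup_{\substack{V\subset Z\setminus\{0\}\\ \#V\leq N}}\|\M_V\|_{L^2(\R^n)\to L^2(\R^n)},
\]
where $Z\subset\R^n$ ranges over the real algebraic sets of dimension at most $m$ and degree at most $D$. Throughout, $D\geq1$ and $N\geq2$ are integers. Implicit constants depend only on $n$, unless a subscript indicates otherwise.

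\subsection{Principal result}
Di Plinio and Parissis \cite[Theorem 1 and \S1.1]{DPP} recently proved that
\begin{equation}\label{eq:old}
\Q_1(D,N)\leq C_nD^{C_n}\exp\bigl(c_n\sqrt{\log(\e+N)}\bigr).
\end{equation}
Our main theorem replaces \eqref{eq:old} by a two-sided estimate.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $D_*\coloneqq\min\bigl\{D,N^{\frac{n-2}{n-1}}\bigr\}$. Then
\begin{equation}\label{eq:main}
\Q_1(D,N)\simeq D_*^{1/2}\log\Bigl(2N\big/D_*^{\frac{n-1}{n-2}}\Bigr).
\end{equation}
In particular, every set $V$ of at most $N$ nonzero points on a real algebraic curve of degree at most $D$ satisfies
\[
\|\M_V\|_{L^2(\R^n)\to L^2(\R^n)}\leq C_n\sqrt D\,\log N,
\]
and the order $\sqrt D\log N$ is attained whenever $N\geq D^3$.
\end{theorem}

The upper bound holds for singular and reducible curves, and the lower bound is attained on unions of lines.

In the plane, Katz \cite{Katz} proved the sharp bounds $\log N$ for the strong type $(2,2)$ and $\sqrt{\log N}$ for the weak type. Alfonseca, Soria and Vargas \cite{ASV} later derived the first of these from an almost orthogonality principle. For curves in higher dimensions, the results of C\'ordoba \cite{Cor} and Barrionuevo \cite{Bar} concern regular samples of a fixed parametrized curve. Arbitrary samples were treated by Christ, Duoandikoetxea and Rubio de Francia \cite{CDR}, for the directional Hilbert transform along curves that meet hyperplanes at most $D$ times. Kim and Pramanik \cite[Theorem 2.1]{KP} sharpened their bound to $\sqrt D\log N$. These two proofs use that the symbol of the Hilbert transform is constant on half-spaces, which has no counterpart for $\M_V$. A logarithmic bound for maximal averages was expected in \cite[p.~202]{CDR}, and Theorem~\ref{thm:main} confirms this expectation for algebraic curves. More background is in the survey \cite{survey}.

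We deduce the upper bound in \eqref{eq:main} from a statement in which no curve appears. Let $h_V(k)$ be the \emph{Hilbert function} of $V$, that is, the dimension of the space of restrictions to $V$ of the real forms (homogeneous polynomials) of degree $k$.

\begin{theorem}\label{thm:hilbert}
For $n\geq2$ and every finite set $V\subset\R^n\setminus\{0\}$,
\begin{equation}\label{eq:hilbert}
\|\M_V\|_{L^2(\R^n)\to L^2(\R^n)}\lesssim\sum_{j\geq0}\Bigl(\frac{h_V(2^j)}{2^j}\Bigr)^{1/2}.
\end{equation}
\end{theorem}

On a curve of degree $D$, B\'ezout's theorem gives $h_V(k)\leq D(k+1)$. This is the only property of the curve that the proof of the upper bound uses.

\subsection{Applications}
Theorem~\ref{thm:hilbert} applies equally to varieties of higher dimension. For these, single-scale bounds with an $N^\eps$ loss were obtained in \cite{DPPvar}, and the multiscale problem is raised in \cite[\S8.1]{DPP}.

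\begin{corollary}\label{cor:var}
Let $2\leq m\leq n-1$ and $D_*\coloneqq\min\{D,N^{1-\frac m{n-1}}\}$. Then
\[
\Q_m(D,N)\simeq D_*^{\frac1{2m}}N^{\frac{m-1}{2m}}.
\]
\end{corollary}

The case $m=n-1$ is the bound $N^{\frac{n-2}{2(n-1)}}$ for arbitrary directions. It was proved for equidistributed directions in \cite{Kim}, and for arbitrary directions in $\R^3$, with a polylogarithmic loss, in \cite{DPP}.

The proof also covers the maximally truncated directional Hilbert transform
\[
\Hi_V^*f(x)\coloneqq\sup_{\substack{v\in V\\ r>0}}\Bigl|\int_{|t|>r}f(x-tv)\,\frac{\d t}t\Bigr|.
\]

\begin{corollary}\label{cor:HT}
Theorems~\ref{thm:main} and~\ref{thm:hilbert} and Corollary~\ref{cor:var} hold with $\Hi_V^*$ in place of $\M_V$.
\end{corollary}

This removes the $N^\eps$ loss from \cite[Theorem 1.2]{KP} and quantifies the dependence on the degree, as asked for in the remarks following that theorem.

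\subsection{Weak type estimates and curves beyond algebraicity}
Call $X_0:[0,1]\to\R^n$ a \emph{canonical curve} if, for some $0\leq k\leq n-1$, it is the first of a sequence of absolutely continuous maps $X_0,\ldots,X_k:[0,1]\to\R^n\setminus\{0\}$ such that
\begin{equation}\label{eq:canonical}
X_{q-1}'=w_qX_q\quad(1\leq q\leq k),\qquad X_k\text{ is constant},
\end{equation}
with integrable weights $w_q>0$ a.e. This class contains the canonical curves of \cite[\S3.1]{DPP} and their injective linear images. In \cite[\S4]{DPP}, the bound $\exp(c_n\sqrt{\log N})$ is proved for such curves under an additional hypothesis, the boundedness of their switch moduli. The next theorem needs no such hypothesis.

\begin{theorem}\label{thm:weak}
Let $n\geq2$ and $N\geq16$, and let $V$ be a set of at most $N$ points on a canonical curve. Then $\|\M_V\|_{L^2\to L^2}\lesssim\log N$, and
\begin{align}
\|\M_V\|_{L^2\to L^{2,\infty}}&\lesssim(\log N)^{1/2}(\log\log N)^{4n},\label{eq:weak}\\
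\|\M_V\|_{L^p\to L^p}&\lesssim_p(\log N)^{1/p}(\log\log N)^{8n/p},\qquad 2<p<\infty.\label{eq:Lp}
\end{align}
If $V$ lies instead on a real algebraic curve of degree at most $D$, then \eqref{eq:weak} and \eqref{eq:Lp} hold with an additional factor $D^{C_n}$.
\end{theorem}

Besicovitch's construction shows that these powers of $\log N$ cannot be lowered, even on a line; see \cite[\S2]{survey}. Two natural statements are not proved here. The first is \eqref{eq:weak} without the iterated logarithm and with the factor $\sqrt D$. The second is the bound $\sqrt D\log N$ for all curves, algebraic or not, that meet hyperplanes at most $D$ times.

\subsection{The mechanism of the proof}
Suppose that a set of directions lies in a convex cone with few generators. On the frequencies of the dual cone, its maximal operator is dominated by a composition of a few one-dimensional ones. We construct nested partitions of $V$ with about $h_V(2^j)$ parts at level $j$. Each part is handled in this way, except on a set of frequencies that carries, on average, a fraction $2^{-j}$ of $\|f\|_2^2$. A decomposition of Rademacher--Menshov type, as in \cite{CDR,KP}, then charges level $j$ with the $j$th term of \eqref{eq:hilbert}.

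The partitions depend on $f$. We draw about $2^j$ frequencies at random with density $|\widehat f|^2$, and measure distances between directions through the logarithmic Gauss map of the resulting hyperplane arrangement; see Kapranov \cite[\S3.1]{Kap} for this map. The exceptional frequencies are estimated by the backwards analysis used for random sampling in computational geometry \cite{CS,Sei}.

What remains is to count the parts without losing a constant factor at each level. Such a loss, compounded by recursion, is the source of the exponential in \eqref{eq:old}. We count each level in one step. Points that are separated for the Gauss map admit forms of degree $O(2^j)$ which peak at one of the points and are smaller by a fixed factor at all the others. Proposition~\ref{prop:packing} shows that a set with this property has cardinality at most a constant times its Hilbert function. The use of the degree of a Gauss map to bound a metric quantity has a precedent in the work of Dedieu, Malajovich and Shub on central paths \cite{DMS}.

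\subsubsection*{Structure of the paper.}
Section~\ref{sec:AO} contains the analysis, Section~\ref{sec:packing} the algebra, and Section~\ref{sec:gauss} the geometry of arrangements. They are combined in Section~\ref{sec:proof}, which proves Theorems~\ref{thm:main} and~\ref{thm:hilbert}. Section~\ref{sec:weak} proves Theorem~\ref{thm:weak} and does not depend on Sections~\ref{sec:packing}--\ref{sec:proof}. The corollaries are proved in Section~\ref{sec:appl}.

\section{The almost orthogonality principle}\label{sec:AO}

We first pass to a Poisson model of $\M_V$, whose symbol factors exactly on polyhedral cones. We then reduce the maximal estimate to the construction of suitable nested partitions.

\subsection{Poisson averages on polyhedral cones}
Let $\Po_{v,r}$ and $\Hi_v$ be the Fourier multipliers with symbols $\e^{-r|\xi\cdot v|}$ and $-i\operatorname{sgn}(\xi\cdot v)$, and set
\[
\A_Vf\coloneqq\sup_{\substack{v\in V\\ r>0}}\bigl(|\Po_{v,r}f|+|\Po_{v,r}\Hi_vf|\bigr).
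\]
The supremum may be restricted to rational $r$. The operator $\Po_{v,r}$ is convolution with a Poisson kernel on the lines parallel to $v$. Hence, writing $\M_v$ for $\M_{\{v\}}$,
\begin{equation}\label{eq:compare}
|\Po_{v,r}f|\leq\M_vf,\qquad \M_Vf\lesssim\sup_{v\in V,\,r>0}\Po_{v,r}|f|\leq\A_V|f|.
\end{equation}
The following lemma is a form of an idea going back to Nagel, Stein and Wainger \cite{NSW}.

\begin{lemma}\label{lem:cone}
Let $u_1,\ldots,u_k\in\R^n$ generate the convex cone $\mathcal K$, and let $V\subset\mathcal K\cup(-\mathcal K)$. If $g\in L^2$ and $\widehat g$ vanishes outside $\{\xi:\xi\cdot u_i\geq0\text{ for all }i\}$, then
\[
\A_Vg\leq2\,\M_{u_1}\cdots\M_{u_k}g\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
Write $v=\pm\sum_ic_iu_i$ with $c_i\geq0$. On the support of $\widehat g$ we have $\pm\xi\cdot v=\sum_ic_i|\xi\cdot u_i|\geq0$. Thus $\Po_{v,r}g=\Po_{u_1,rc_1}\cdots\Po_{u_k,rc_k}g$ and $\Hi_vg=\mp ig$. Now apply \eqref{eq:compare} to each factor.
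\end{proof}

\subsection{Nested partitions}
A \emph{partition tree} for $V$ with constant $K$ consists of partitions $\cP_0,\ldots,\cP_J$ of $V$, each refining the preceding one, and of measurable sets $\Gamma_j(\Delta)\subset\R^n$ for $\Delta\in\cP_j$. We require that $\Gamma_J(\Delta)=\varnothing$ for all $\Delta\in\cP_J$, and that
\begin{equation}\label{eq:tree}
\|\A_\Delta g\|_2\leq K\|g\|_2\quad\text{whenever $\Delta\in\cP_j$ and $\widehat g=0$ on $\Gamma_j(\Delta)$}.
\end{equation}
For $\Delta\in\cP_j$ and $0\leq i<j$, we write $\Gamma_i(\Delta)$ for the set attached to the part of $\cP_i$ that contains $\Delta$. We also put $\Gamma_{-1}(\Delta)\coloneqq\R^n$.

\begin{proposition}\label{prop:AO}
Let $\|f\|_2=1$ and $\d\mu\coloneqq|\widehat f|^2\d\xi$. There is a probability measure $\nu$ on $V$, depending only on $V$ and $f$, such that every partition tree with constant $K$ satisfies
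\begin{equation}\label{eq:AO}
\|\A_Vf\|_2\leq K\sum_{j=0}^J\sum_{\Delta\in\cP_j}\nu(\Delta)^{1/2}\mu\bigl(\Gamma_{j-1}(\Delta)\bigr)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $F\coloneqq\A_Vf$, a nonzero element of $L^2$. Partition $\R^n$ into measurable sets $E_v$, $v\in V$, with $F=\A_{\{v\}}f$ on $E_v$. Put $E_\Delta\coloneqq\bigcup_{v\in\Delta}E_v$ and $\nu(\Delta)\coloneqq\|F\ind_{E_\Delta}\|_2^2/\|F\|_2^2$.

For $\Delta\in\cP_j$, let $f_{j,\Delta}$ be the Fourier restriction of $f$ to $\bigcap_{i<j}\Gamma_i(\Delta)\setminus\Gamma_j(\Delta)$. Fix $v$. As $\Delta$ runs through the $J+1$ parts containing $v$, these frequency sets partition $\R^n$, because the last set $\Gamma_J(\Delta)$ is empty. The corresponding functions $f_{j,\Delta}$ therefore add up to $f$. By sublinearity and \eqref{eq:tree},
\[
\|F\|_2^2\leq\sum_{j=0}^J\sum_{\Delta\in\cP_j}\int_{E_\Delta}F\,\A_\Delta f_{j,\Delta}\leq K\|F\|_2\sum_{j=0}^J\sum_{\Delta\in\cP_j}\nu(\Delta)^{1/2}\|f_{j,\Delta}\|_2.
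\]
Finally, $\|f_{j,\Delta}\|_2^2\leq\mu(\Gamma_{j-1}(\Delta))$.
\end{proof}

\section{Peak polynomials and the Hilbert function}\label{sec:packing}

Suppose that for each point of a finite set $Y$ there is a form of degree $k$ vanishing at all the other points but not at that one. Then $\#Y=h_Y(k)$. This section proves a stable version of this fact, in which vanishing is weakened to being smaller by a fixed factor.

\begin{proposition}\label{prop:packing}
Let $Y\subset\R^n\setminus\{0\}$ be finite, and let $k\geq1$, $0<\gamma<1$ and $\Omega:Y\to(0,\infty)$. Suppose that for each $p\in Y$ there is a form $\psi_p$ of degree $k$ with
\[
\psi_p(p)=\Omega(p),\qquad|\psi_p(q)|\leq\gamma\,\Omega(q)\quad\text{for all }q\in Y\setminus\{p\}.
\]
Then $\#Y\lesssim_{\gamma}h_Y(k)$.
\end{proposition}

Alon's bound for the rank of a perturbed identity matrix \cite{Alon} also rests on taking entrywise products. Here there is no logarithmic loss, because in a fixed number of variables such products increase the rank only by a bounded factor. That is the content of the next lemma, a standard consequence of Macaulay's description of Hilbert functions.

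\begin{lemma}\label{lem:growth}
For finite $Y\subset\R^n\setminus\{0\}$, the function $h_Y$ is nondecreasing and $h_Y(2k)\leq3^nh_Y(k)$.
\end{lemma}

\begin{proof}
Multiplication by a linear form with no zeros on $Y$ shows that $h_Y$ is nondecreasing.

Order the monomials of each degree lexicographically. Call a monomial \emph{standard} if, on $Y$, it is not a linear combination of smaller monomials of the same degree. There are exactly $h_Y(k)$ standard monomials of degree $k$. A multiple of a nonstandard monomial is nonstandard, so every divisor of a standard monomial is standard.

Given a standard $x^\alpha$ of degree $2k$, round each entry of $\alpha/2$ up or down so as to obtain a divisor $x^{\alpha'}$ of degree $k$. Since $|\alpha_i-2\alpha_i'|\leq1$ for all $i$, each $\alpha'$ arises from at most $3^n$ exponents $\alpha$.
\end{proof}

For a space $U$ of real functions on $Y$ and a weight $w:Y\to(0,\infty)$, define
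\[
b_{U,w}(p)\coloneqq\max_{u\in U\setminus\{0\}}\frac{w(p)u(p)^2}{\sum_{q\in Y}w(q)u(q)^2}.
\]
If $(u_i)$ is an orthonormal basis of $U$ in $\ell^2(w)$, then $b_{U,w}(p)=w(p)\sum_iu_i(p)^2$. Hence
\begin{equation}\label{eq:trace}
\sum_{p\in Y}b_{U,w}(p)=\dim U.
\end{equation}
The proof below chooses $w$ so that all these numbers are small. The variational argument used for this is that of Barthe \cite{Barthe}; see also Forster \cite{Forster}.

\begin{proof}[Proof of Proposition~\ref{prop:packing}]
Put $\beta\coloneqq9^{-n}$. Raising $\psi_p$ and $\Omega$ to a power $2^a$, with $a$ depending on $n$ and $\gamma$, and using Lemma~\ref{lem:growth}, we may assume that $\gamma^2\leq\beta$. We claim that then $\beta\#Y\leq h_Y(k)$.

Suppose not. The hypothesis passes to subsets, so we may take $Y$ to be a minimal counterexample. With $h\coloneqq h_Y(k)$, this means that
\begin{equation}\label{eq:minimal}
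\beta\#Y>h,\qquad\beta\#Y'\leq h_{Y'}(k)\quad\text{for all }Y'\subsetneq Y.
\end{equation}
Let $U$ and $U'$ be the spaces of restrictions to $Y$ of the forms of degree $k$ and $2k$, respectively.

\emph{Choice of the weight.} Let $a_p\in\R^h$ be the vector of values at $p$ of a fixed basis of $U$. The vectors $a_p$, $p\in Y'$, have rank $h_{Y'}(k)$. For $t\in[0,\infty)^Y$ put
\[
G(t)\coloneqq\sum_{p\in Y}\e^{-t_p}a_pa_p^{\mathsf T},\qquad\Phi(t)\coloneqq\log\det G(t)+\beta\sum_{p\in Y}t_p.
\]
Scan the points in order of increasing $t_p$, keeping $p$ whenever $a_p$ is independent of the vectors already kept. This produces a set $I$ of $h$ points. With $Y_\tau\coloneqq\{p:t_p\leq\tau\}$, we have $\#(I\setminus Y_\tau)=h-h_{Y_\tau}(k)$. Moreover, $\log\det G(t)\geq-C-\sum_{p\in I}t_p$ with $C$ independent of $t$, because there are finitely many possible $I$. By \eqref{eq:minimal},
\[
\Phi(t)\geq-C+\int_0^{\max_pt_p}\bigl[\beta\#(Y\setminus Y_\tau)-h+h_{Y_\tau}(k)\bigr]\d\tau\geq-C+(\beta\#Y-h)\max_pt_p.
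\]
Thus $\Phi$ attains its minimum on $[0,\infty)^Y$. Let $t$ be a minimizer and $w(p)\coloneqq\e^{-t_p}$. Since each $t_p$ may be increased,
\[
0\leq\partial_{t_p}\Phi(t)=\beta-w(p)\,a_p^{\mathsf T}G(t)^{-1}a_p=\beta-b_{U,w}(p),\qquad p\in Y.
\]

\emph{Multiplication by the peak polynomials.} Fix $p$, and choose $u\in U$ with $\sum_qw(q)u(q)^2=1$ and $w(p)u(p)^2=b_{U,w}(p)$. Test $b_{U',w'}(p)$, where $w'\coloneqq w/\Omega^2$, on the function $u\psi_p\in U'$. This gives
\[
b_{U',w'}(p)\geq\frac{b_{U,w}(p)}{b_{U,w}(p)+\gamma^2}\geq\frac{b_{U,w}(p)}{2\beta}.
\]
Summing over $p$ and using \eqref{eq:trace}, we obtain $h_Y(2k)\geq\frac129^nh_Y(k)$. This contradicts Lemma~\ref{lem:growth}.
\end{proof}

\section{The Gauss map of a hyperplane arrangement}\label{sec:gauss}

To a tuple of frequencies we now attach a distance on $V$ with three properties. It admits peak polynomials. Its small balls satisfy \eqref{eq:tree} outside an explicit set of frequencies. Finally, that set has small measure when the tuple is chosen at random.

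\subsection{The distance}
Let $R=(\xi_1,\ldots,\xi_\ell)$ be a tuple of vectors in $\R^n$, with $\ell>n$. For each $n$-element set $S\subset\{1,\ldots,\ell\}$, let $\xi_S$ be the matrix with rows $\xi_s$, $s\in S$, and put
\[
\omega_S(x)\coloneqq\det(\xi_S)\prod_{i\notin S}\xi_i\cdot x,\qquad\Omega(x)\coloneqq\max_S|\omega_S(x)|.
\]
Each $\omega_S$ is a form of degree $\ell-n$. We call $R$ \emph{generic} if, for every $v\in V$, all $\xi_i\cdot v$ are nonzero and the numbers $|\omega_S(v)|$ are nonzero and distinct.

Almost every tuple is generic. Indeed, each excluded coincidence is a polynomial equation in $R$. The equation $\omega_S(v)^2=\omega_{S'}(v)^2$ is not an identity, as one sees by setting $\xi_s=\xi_t$ for some $s\in S\setminus S'$ and $t\in S\setminus\{s\}$.

For generic $R$, define
\[
d_R(v,q)\coloneqq\min_{\pm}\max_S\Bigl|\frac{\omega_S(v)}{\Omega(v)}\pm\frac{\omega_S(q)}{\Omega(q)}\Bigr|,\qquad v,q\in V.
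\]
This is a pseudometric on $V$, bounded by $2$. The $\omega_S$ are the Pl\"ucker coordinates of the logarithmic Gauss map of the arrangement $\{\xi_i^\perp\}$, although we shall not use this interpretation.

\subsection{Coordinates at a point}
Fix $v\in V$, and let $S$ be the set that maximizes $|\omega_S(v)|$. Let $(u_t)_{t\in S}$ be the basis of $\R^n$ determined by $\xi_s\cdot u_t=\delta_{st}\,\xi_s\cdot v$ for $s,t\in S$. Every $q\in V$ can be written as
\[
q=\sum_{t\in S}y_tu_t,\qquad y_t=\frac{\xi_t\cdot q}{\xi_t\cdot v}\neq0,
\]
and in particular $v=\sum_tu_t$. For $1\leq i\leq\ell$ and $t\in S$, put
\begin{equation}\label{eq:z}
c_{it}\coloneqq\frac{\xi_i\cdot u_t}{\xi_i\cdot v},\qquad z_{it}(q)\coloneqq\frac{y_t\,\xi_i\cdot u_t}{\xi_i\cdot q}=\frac{c_{it}y_t}{\sum_{s\in S}c_{is}y_s}.
\end{equation}
The rows of the $\ell\times n$ matrix $z(q)$ sum to $1$, those indexed by $S$ form the identity matrix, and $z_{it}(v)=c_{it}$. Multiplicativity of the determinant gives
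\begin{equation}\label{eq:minors}
\det\bigl(z_{it}(q)\bigr)_{i\in S',\,t\in S}=\frac{\omega_{S'}(q)}{\omega_S(q)},\qquad\#S'=n.
\end{equation}
In particular, each entry $z_{it}$ is either identically zero or equal to $\pm\omega_{S'}/\omega_S$, where $S'$ and the sign do not depend on $q$. By the choice of $S$, it follows that $|c_{it}|\leq1$.

Each row of $(c_{it})$ has an entry $c_{is}\geq1/n$. For $s,t\in S$, set
\[
\theta_{st}\coloneqq\max\{|c_{it}|:1\leq i\leq\ell,\ c_{is}\geq1/n\}.
\]
The index $i=s$ is always admissible here. Let $I$ be a set of at most $n^2$ indices that contains a maximizing index for each pair $(s,t)$, and put
\[
\eta(q)\coloneqq\max_{s,t\in S}\theta_{st}\Bigl|\frac{y_t}{y_s}-1\Bigr|,\qquad\sigma(q)\coloneqq\Bigl(\sum_{i\in I}\sum_{t\in S}\bigl(z_{it}(q)-c_{it}\bigr)^2\Bigr)^{1/2}.
\]
The next lemma says that, near $v$, the distance is controlled by a number of coordinates that does not depend on $\ell$.

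\begin{lemma}\label{lem:local}
Each of the inequalities
\[
\sigma(q)\lesssim d_R(v,q),\qquad\eta(q)\lesssim\sigma(q),\qquad d_R(v,q)\lesssim\eta(q)
\]
holds whenever its right-hand side is at most $1/(2n)$.
\end{lemma}

\begin{proof}
Let $d\coloneqq d_R(v,q)\leq1/2$. Since $|\omega_S(v)|=\Omega(v)$, we have $|\omega_S(q)|\geq\Omega(q)/2$. Hence each ratio $\omega_{S'}/\omega_S$ changes by at most $4d$ from $v$ to $q$. Therefore $|z_{it}(q)-c_{it}|\leq4d$ for all $i$ and $t$, which gives the first inequality.

Let $\sigma(q)\leq1/(2n)$. Given $s$ and $t$, let $i\in I$ be a maximizing index for $\theta_{st}$. Then $z_{is}(q)\geq1/(2n)$, and \eqref{eq:z} gives
\[
\theta_{st}\Bigl|\frac{y_t}{y_s}-1\Bigr|=\frac{|c_{is}z_{it}(q)-c_{it}z_{is}(q)|}{z_{is}(q)}\leq4n\,\sigma(q).
\]

Finally, let $\eta(q)\leq1/(2n)$. Given any index $i$, choose $s$ with $c_{is}\geq1/n$ and put $\eps_t\coloneqq c_{it}(y_t/y_s-1)$. Then $|\eps_t|\leq\eta(q)$, and by \eqref{eq:z}
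\[
z_{it}(q)=\frac{c_{it}+\eps_t}{1+\sum_{t'\in S}\eps_{t'}}=c_{it}+O(\eta(q)).
\]
So all the minors \eqref{eq:minors} change by $O(\eta(q))$ from $v$ to $q$. At $v$ their largest absolute value is $1$. Normalizing the vector of minors at $q$ gives $d_R(v,q)\lesssim\eta(q)$.
\end{proof}

We record two consequences. There is $c_0>0$, depending only on $n$, such that
\begin{equation}\label{eq:c0}
d_R(v,q)\leq c_0\implies\eta(q)\leq1/n.
\end{equation}
Also, since $d_R\leq2$, we have $d_R(v,q)\lesssim\sigma(q)$ for all $q\in V$, with no smallness assumption.

\begin{lemma}\label{lem:peak}
There is a form $\psi_v$ of degree $2(\ell-n)$ such that
\[
\psi_v(v)=\Omega(v)^2,\qquad|\psi_v(q)|\leq\Omega(q)^2\exp\bigl(-c_1d_R(v,q)^2\bigr)\quad(q\in V),
\]
where $c_1>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Each $\omega_S\,(z_{it}-c_{it})$ is a form of degree $\ell-n$, bounded in absolute value by $2\Omega$. Hence $\omega_S^2\sigma^2$ is a form of degree $2(\ell-n)$, with $0\leq\omega_S^2\sigma^2\leq4n^3\Omega^2$. Put
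\[
\psi_v\coloneqq\omega_S^2-\frac{\omega_S^2\sigma^2}{8n^3}.
\]
Then $\psi_v(v)=\Omega(v)^2$, and on $V$ we have $|\psi_v|\leq\Omega^2\max\{\frac12,1-\sigma^2/(8n^3)\}$. The claim follows from $d_R(v,q)\lesssim\sigma(q)$ and $d_R\leq2$.
\end{proof}

\subsection{The exceptional frequencies}
With the same notation, define
\[
G_s\coloneqq\{\xi:|\xi\cdot u_t|\leq\theta_{st}|\xi\cdot v|\text{ for all }t\in S\},\qquad\Gamma(v,R)\coloneqq\R^n\setminus\bigcup_{s\in S}G_s.
\]

\begin{lemma}\label{lem:ball}
Let $\Delta\subset\{q\in V:d_R(v,q)\leq c_0\}$. If $\widehat g=0$ on $\Gamma(v,R)$, then $\|\A_\Delta g\|_2\lesssim\|g\|_2$.
\end{lemma}

\begin{proof}
Splitting $g$ into at most $2n$ pieces with disjoint Fourier supports, we may assume that $\widehat g$ vanishes outside $G_s\cap\{\xi\cdot v\geq0\}$ for one $s$. The opposite half of $G_s$ is treated by changing signs. If some $\theta_{st}$ is zero, then $G_s$ is a null set and there is nothing to prove.

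Otherwise, put $w_t\coloneqq u_t/\theta_{st}$. Then $\xi\cdot(v\pm w_t)\geq0$ on the support of $\widehat g$, for all $t$. For $q\in\Delta$, the numbers $a_t\coloneqq\theta_{st}(y_t/y_s-1)$ satisfy $|a_t|\leq1/n$ by \eqref{eq:c0}, and
\[
\frac q{y_s}=v+\sum_{t\in S}a_tw_t=\frac1{2n}\sum_{t\in S}\bigl[(1+na_t)(v+w_t)+(1-na_t)(v-w_t)\bigr].
\]
All the coefficients on the right are nonnegative. Apply Lemma~\ref{lem:cone} with the $2n$ generators $v\pm w_t$.
\end{proof}

\begin{lemma}\label{lem:random}
Let $\mu$ be an absolutely continuous probability measure on $\R^n$, and let $\xi_1,\ldots,\xi_\ell$ be independent with law $\mu$. Then, for every $v\in V$,
\[
\mathbb E\,\mu\bigl(\Gamma(v,R)\bigr)\leq\frac{n+n^2}{\ell+1}.
\]
\end{lemma}

\begin{proof}
Draw one more independent vector $\xi_{\ell+1}$. The left-hand side is the probability that $\xi_{\ell+1}\in\Gamma(v,R)$. Almost surely, both $R$ and $R'\coloneqq(\xi_1,\ldots,\xi_{\ell+1})$ are generic.

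Form $S$, $u_t$, $c_{it}$ and $\theta_{st}$ for $R'$. Call an index $i$ \emph{essential} if $i\in S$, or if $i$ is the only maximizing index for some $\theta_{st}$. At most $n+n^2$ indices are essential, and the definition is invariant under permutations of $R'$. So $\ell+1$ is essential with probability at most $(n+n^2)/(\ell+1)$.

Suppose that $\ell+1$ is not essential. Passing from $R$ to $R'$ multiplies every $\omega_{S'}(v)$ with $\ell+1\notin S'$ by the same factor. Hence $R$ and $R'$ have the same $S$ and the same $u_t$, and therefore also the same $\theta_{st}$. Choose $s$ with $c_{\ell+1,s}\geq1/n$. Then $|c_{\ell+1,t}|\leq\theta_{st}$ for all $t$, which says that $\xi_{\ell+1}\in G_s$.
\end{proof}

\section{Proofs of the maximal estimates and of their sharpness}\label{sec:proof}

We now assemble the partition tree, prove Theorem~\ref{thm:hilbert}, and deduce Theorem~\ref{thm:main}.

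\subsection{Construction of the partitions}

\begin{proposition}\label{prop:partitions}
For $0\leq j<J$, let $R_j$ be a generic tuple of length $n+2^j$, and write $d_j\coloneqq d_{R_j}$. There are partitions $\cP_0,\ldots,\cP_{J-1}$ of $V$, each refining the preceding one, such that $\#\cP_j\lesssim h_V(2^j)$ and every part of $\cP_j$ has $d_j$-diameter at most $c_0$.
\end{proposition}

\begin{proof}
Put $\eps\coloneqq c_0/14$, and consider the pseudometrics
\[
\rho_j\coloneqq\max_{0\leq i\leq j}2^{(j-i)/4}d_i.
\]
Let $V_j\subset V$ be a maximal set whose points are at mutual $\rho_j$-distance greater than $\eps$.

We first bound $\#V_j$. Let $\Omega_i$ and $\psi_{p,i}$ be the functions of Lemma~\ref{lem:peak} for the tuple $R_i$, and put
\[
k_i\coloneqq\lceil2^{(j-i)/2}\rceil,\qquad\Psi_p\coloneqq\prod_{i\leq j}\psi_{p,i}^{k_i},\qquad\widetilde\Omega\coloneqq\prod_{i\leq j}\Omega_i^{2k_i}.
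\]
The form $\Psi_p$ has degree $\sum_{i\leq j}2^{i+1}k_i\leq2^{j+4}$, and $\Psi_p(p)=\widetilde\Omega(p)$. For distinct $p,q\in V_j$ we have $\sum_ik_id_i(p,q)^2\geq\rho_j(p,q)^2>\eps^2$, so
\[
|\Psi_p(q)|\leq\e^{-c_1\eps^2}\widetilde\Omega(q).
\]
Proposition~\ref{prop:packing} and Lemma~\ref{lem:growth} give $\#V_j\lesssim h_V(2^{j+4})\lesssim h_V(2^j)$.

By maximality, there is a map $\pi_j:V\to V_j$ with $\rho_j(v,\pi_jv)\leq\eps$ for all $v$. Put $\alpha_j\coloneqq\pi_j\circ\pi_{j+1}\circ\cdots\circ\pi_{J-1}$, and let $\cP_j$ consist of the nonempty fibers of $\alpha_j$. These partitions are nested, and $\#\cP_j\leq\#V_j$. Since $d_j\leq2^{-(i-j)/4}\rho_i$ for $i\geq j$,
\[
d_j(v,\alpha_jv)\leq\eps\sum_{i\geq j}2^{-(i-j)/4}<7\eps.
\]
Hence each fiber has $d_j$-diameter at most $14\eps=c_0$.
\end{proof}

\subsection{The bound by the Hilbert function}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
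By \eqref{eq:compare}, it suffices to prove \eqref{eq:hilbert} for $\A_V$. Let $\|f\|_2=1$, and let $\mu$ and $\nu$ be as in Proposition~\ref{prop:AO}. Fix $J\geq1$ with $2^J\geq\#V$. For $0\leq j<J$, let $R_j$ consist of $n+2^j$ independent samples from $\mu$. These tuples are almost surely generic.

Take the partitions of Proposition~\ref{prop:partitions}, and let $\cP_J$ be the partition into singletons, with $\Gamma_J\coloneqq\varnothing$. For $j<J$ and $\Delta\in\cP_j$, choose a point $v_\Delta\in\Delta$ that minimizes $\mu(\Gamma(v,R_j))$ over $v\in\Delta$, and set $\Gamma_j(\Delta)\coloneqq\Gamma(v_\Delta,R_j)$. By Lemma~\ref{lem:ball} and the $L^2$ bounds for a single direction, this is a partition tree with constant $K\lesssim1$.

Put $m_{-1}\coloneqq1$ and
\[
m_j\coloneqq\sum_{v\in V}\nu(\{v\})\,\mu\bigl(\Gamma(v,R_j)\bigr),\qquad0\leq j<J.
\]
The choice of the points $v_\Delta$ gives $\sum_{\Delta\in\cP_j}\nu(\Delta)\mu(\Gamma_{j-1}(\Delta))\leq m_{j-1}$. By \eqref{eq:AO} and the Cauchy--Schwarz inequality, almost surely
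\[
\|\A_Vf\|_2\lesssim\sum_{j=0}^{J-1}\bigl(h_V(2^j)\,m_{j-1}\bigr)^{1/2}+\bigl(\#V\,m_{J-1}\bigr)^{1/2}.
\]
The left-hand side and the measure $\nu$ are not random. Lemma~\ref{lem:random} therefore gives $\mathbb E\,m_j\lesssim2^{-j}$. Taking expectations and using Jensen's inequality, we obtain
\[
\|\A_Vf\|_2\lesssim\sum_{j=0}^{J-1}\bigl(2^{-j}h_V(2^j)\bigr)^{1/2}+1.
\]
The last term is absorbed by the term $j=0$.
\end{proof}

\subsection{Algebraic curves}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $V\subset Z\setminus\{0\}$, where $\dim Z\leq1$, $\deg Z\leq D$ and $\#V\leq N$. By B\'ezout's theorem, a polynomial of degree $k$ that vanishes at $\delta k+1$ points of an irreducible curve of degree $\delta$ vanishes on the whole curve. Such a component therefore contributes at most $\delta k+1$ to $h_V(k)$, while an isolated point contributes at most $1$. So $h_V(k)\leq D(k+1)$.

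We also have $h_V(k)\leq N$ and $h_V(k)\leq\binom{k+n-1}{n-1}$. Since $\min\{k^{n-2},N/k\}\leq N^{\frac{n-2}{n-1}}$, these three bounds give
\[
\frac{h_V(k)}k\lesssim\min\Bigl\{k^{n-2},\,D_*,\,\frac Nk\Bigr\},\qquad k\geq1.
\]
In \eqref{eq:hilbert}, the terms with $2^j\leq D_*^{1/(n-2)}$ and those with $2^j\geq N/D_*$ are dominated by geometric series with sum $O(D_*^{1/2})$. At most $\log_2\bigl(2N/D_*^{\frac{n-1}{n-2}}\bigr)$ terms remain, and each is $O(D_*^{1/2})$.
\end{proof}

For the lower bound we use a product set of directions. Such sets also give sharp examples for the directional Hilbert transform; see \cite[\S\S2--3]{KP}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Put
\[
A\coloneqq\max\bigl\{1,\lfloor\tfrac12D_*^{1/(n-2)}\rfloor\bigr\},\qquad B\coloneqq\lfloor N/A^{n-2}\rfloor.
\]
If $A=1$, then $B=N\geq2$. If $A>1$, then $(2A)^{n-1}\leq N$. In both cases $B\geq2A$. Moreover,
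\begin{equation}\label{eq:AB}
A^{n-2}\simeq D_*,\qquad\log(B/A)\gtrsim\log\Bigl(2N\big/D_*^{\frac{n-1}{n-2}}\Bigr).
\end{equation}
Write $x=(x_1,x_2,x')$ with $x'\in\R^{n-2}$, and let
\[
V\coloneqq\bigl\{(1,b/B,a/A):b\in\{1,\ldots,B\},\ a\in\{1,\ldots,A\}^{n-2}\bigr\}.
\]
This set has at most $N$ points and lies on $A^{n-2}\leq D$ lines. With $\delta\coloneqq(A/B)^{1/2}$, define
\[
f(x)\coloneqq\frac1{x_1}\ind_{\{\delta\leq x_1\leq1,\ |x_2|\leq2x_1,\ |x'|_\infty\leq2\}}(x),\qquad\|f\|_2^2=4^{n-1}\log\frac1\delta.
\]
For $a\in\{1,\ldots,A\}^{n-2}$, let
\[
E_a\coloneqq\bigl\{x:A\leq x_1\leq A/\delta,\ \ 0\leq x_2\leq x_1,\ \ |x'-x_1a/A|_\infty<\tfrac12\bigr\}.
\]
These sets are pairwise disjoint, and $\int_{E_a}x_1^{-2}\,\d x=\log(1/\delta)$.

Given $x\in E_a$, choose $b$ with $|x_2-x_1b/B|\leq x_1/B\leq\delta$, and let $v=(1,b/B,a/A)$. For $\delta\leq s\leq1$, the point $x-(x_1-s)v$ has first coordinate $s$. Its second coordinate is at most $\delta+s\leq2s$ in absolute value, and the remaining ones are at most $3/2$. So $f$ equals $1/s$ at this point, and
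\[
\M_Vf(x)\geq\frac1{2x_1}\int_\delta^1\frac{\d s}s=\frac{\log(1/\delta)}{2x_1}.
\]
Consequently $\|\M_Vf\|_2^2\gtrsim A^{n-2}\log^3(1/\delta)$, whence
\[
\|\M_V\|_{2\to2}\gtrsim A^{(n-2)/2}\log(B/A).
\]
Together with \eqref{eq:AB}, this proves \eqref{eq:main}. If $N\geq D^3$, then $D_*=D$ and $N/D^{\frac{n-1}{n-2}}\geq N^{1/3}$, which gives the last assertion of the theorem.
\end{proof}

\section{Canonical curves and the weak type estimate}\label{sec:weak}

On a canonical curve, the classical Budan--Fourier count provides a partition tree that does not depend on $f$. Its exceptional sets have bounded overlap and are unions of boundedly many polyhedral cones. We use this in a $TT^*$ argument, a method applied to the planar problem in \cite{ASV}.

\subsection{Sign changes}
Let $X_0,\ldots,X_k$ be as in \eqref{eq:canonical}. Assign one parameter value to each point of $V$, and order $V$ accordingly. Split $V$ into two consecutive blocks $V^-$ and $V^+$ whose sizes differ by at most one. Repeat this until only singletons remain, which takes at most $L\coloneqq\lceil\log_2N\rceil$ generations.

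We discard the null set of frequencies $\xi$ for which some $\xi\cdot X_q$ vanishes at one of the chosen parameter values. Let $\kappa(\xi,t)$ be the number of sign changes in the sequence $\xi\cdot X_0(t),\ldots,\xi\cdot X_k(t)$.

\begin{lemma}\label{lem:budan}
If $a<b$ are two of the chosen parameter values, then $\xi\cdot X_0$ has at most $\kappa(\xi,a)-\kappa(\xi,b)$ zeros in $(a,b)$.
\end{lemma}

\begin{proof}
Put $g_q\coloneqq\xi\cdot X_q$, and let $Z_q$ be its number of zeros in $(a,b)$. Let $\chi_q(t)$ be $1$ if $g_{q-1}(t)g_q(t)<0$, and $0$ otherwise. Since $Z_k=0$, it suffices to show that
\[
Z_{q-1}\leq Z_q+\chi_q(a)-\chi_q(b),\qquad1\leq q\leq k.
\]
If $Z_{q-1}=0$, the only case to check is $\chi_q(a)=0$, $\chi_q(b)=1$, and then $g_q$ changes sign.

Let $Z_{q-1}\geq1$. As $g_{q-1}'=w_qg_q$ with $w_q>0$ a.e., the function $g_q$ vanishes between any two zeros of $g_{q-1}$. If $\chi_q(a)=0$, it also vanishes before the first of them, since $|g_{q-1}|$ increases initially. If $\chi_q(b)=1$, it vanishes after the last of them for the analogous reason.
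\end{proof}

For a block $I$ with first and last parameter values $a\leq b$, put $\kappa_I(\xi)\coloneqq\kappa(\xi,a)-\kappa(\xi,b)$. By Lemma~\ref{lem:budan}, $\kappa(\xi,\cdot)$ is nonincreasing on the chosen parameter values. Hence
\begin{equation}\label{eq:superadd}
0\leq\kappa_I\leq n-1,\qquad\kappa_{I^-}+\kappa_{I^+}\leq\kappa_I,
\end{equation}
and $\kappa_I=0$ if $I$ is a singleton.

A \emph{chamber} of a finite set $U\subset\R^n\setminus\{0\}$ is a connected component of the complement of the hyperplanes $u^\perp$, $u\in U$. We write $\Pi_\Sigma$ for the Fourier projection onto $\Sigma$.

\begin{lemma}\label{lem:chamber}
Let $I$, $a$ and $b$ be as above, and let $U$ be a set of at most $4n$ nonzero vectors containing all $X_q(a)$ and $X_q(b)$. If $\Sigma$ is a chamber of $U$ on which $\kappa_I=0$, then for $2\leq p<\infty$ and $g\in L^2\cap L^{p'}$,
\[
\|\A_I\Pi_\Sigma g\|_{p'}\lesssim p^{8n}\|g\|_{p'}.
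\]
\end{lemma}

\begin{proof}
Change the signs of the vectors in $U$ so that $\Sigma=\{\xi:\xi\cdot u>0\text{ for all }u\in U\}$. Let $v\in I$. By Lemma~\ref{lem:budan}, for almost every $\xi\in\Sigma$ the number $\xi\cdot v$ has the sign of $\xi\cdot X_0(a)$, and this sign is constant on $\Sigma$. By Farkas' lemma, $v$ or $-v$ belongs to the convex cone generated by $U$.

Lemma~\ref{lem:cone} now dominates $\A_I\Pi_\Sigma g$ by at most $4n$ one-dimensional maximal operators applied to $\Pi_\Sigma g$. The operator $\Pi_\Sigma$ is a product of at most $4n$ half-space projections. Each of these operators has norm $O(p)$ on $L^{p'}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weak}}
\emph{The strong type.} Let $\cP_j$ be the $j$th generation of blocks, with singletons repeated in later generations, and put $\Gamma_j(I)\coloneqq\{\kappa_I>0\}$. By Lemma~\ref{lem:chamber} with $p=2$, this is a partition tree with constant $K\lesssim1$. By \eqref{eq:superadd}, the sets $\Gamma_j(I)$ of one generation overlap at most $n-1$ times, and each block has at most two children. The Cauchy--Schwarz inequality then bounds each inner sum in \eqref{eq:AO} by $(2n)^{1/2}$. Hence $\|\M_V\|_{2\to2}\lesssim L$.

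\smallskip
\emph{The weak type.} Consider the linearizations $Tf(x)=\Po_{v(x),r(x)}f(x)$, where $v(x)\in V$ and $r(x)>0$ are measurable and countably valued. Let $W$ be the least number, not smaller than $1$, such that
\[
\|T^*\ind_E\|_2\leq W|E|^{1/2}
\]
for all such $T$ and all sets $E$ of finite measure. It is finite because $V$ is finite. By \eqref{eq:compare} and duality, $\|\M_V\|_{L^2\to L^{2,\infty}}\lesssim W$.

Fix $T$, $E$ and $p\geq2$. For a block $I$, put
\[
E_I\coloneqq\{x\in E:v(x)\in I\},\qquad F_I\coloneqq T^*\ind_{E_I}.
\]
Then $F_I=F_{I^-}+F_{I^+}$. Since $T$ is positive and preserves constants, $\|F_I\|_1=|E_I|$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|F_I\|_{p'}\leq\|F_I\|_1^{1-2/p}\|F_I\|_2^{2/p}\leq W^{2/p}|E_I|^{1/p'}.
\end{equation}
Define the energy
\[
\mathcal E_I\coloneqq\int_{\R^n}\frac{|\widehat F_I(\xi)|^2}{\max\{1,\kappa_I(\xi)\}}\,\d\xi.
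\]
Where both $\kappa_{I^-}$ and $\kappa_{I^+}$ are positive, \eqref{eq:superadd} and the Cauchy--Schwarz inequality give
\[
\frac{|\widehat F_I|^2}{\kappa_I}\leq\frac{|\widehat F_{I^-}|^2}{\kappa_{I^-}}+\frac{|\widehat F_{I^+}|^2}{\kappa_{I^+}}.
\]
Elsewhere we expand the square and use $\kappa_{I^\pm}\leq\kappa_I$. Let $U$ consist of the vectors $X_q$ at the endpoints of $I^-$ and $I^+$. The functions $\kappa_I$ and $\kappa_{I^\pm}$ are constant on each of the $O(1)$ chambers of $U$. Therefore
\[
\mathcal E_I\leq\mathcal E_{I^-}+\mathcal E_{I^+}+2\sum_\Sigma\bigl|\langle F_{I^-},\Pi_\Sigma F_{I^+}\rangle\bigr|,
\]
where the sum is over the chambers on which $\kappa_{I^-}\kappa_{I^+}=0$.

Suppose that $\kappa_{I^-}=0$ on $\Sigma$; the other case is symmetric. By Lemma~\ref{lem:chamber} and \eqref{eq:holder},
\[
\bigl|\langle F_{I^-},\Pi_\Sigma F_{I^+}\rangle\bigr|\leq\int_{E_{I^-}}\A_{I^-}\Pi_\Sigma F_{I^+}\lesssim p^{8n}|E_{I^-}|^{1/p}\|F_{I^+}\|_{p'}\leq p^{8n}W^{2/p}|E_I|.
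\]
For a singleton $I$, the maximal theorem in one direction gives $\mathcal E_I\lesssim|E_I|$. The sets $E_I$ of one generation are disjoint, so summing over the tree yields
\[
\|T^*\ind_E\|_2^2\leq n\,\mathcal E_V\lesssim Lp^{8n}W^{2/p}|E|.
\]
Thus $W^2\lesssim Lp^{8n}W^{2/p}$ for every $p\geq2$. Taking $p=2$ shows that $W\lesssim L$. Taking next $p=2+\log L$, we have $W^{2/p}\lesssim1$, and hence
\[
W\lesssim L^{1/2}(2+\log L)^{4n}.
\]
This is \eqref{eq:weak}. Marcinkiewicz interpolation with the trivial $L^\infty$ bound gives \eqref{eq:Lp}.

\smallskip
\emph{Algebraic curves.} We use the following consequence of the decomposition theorem in \cite[\S6.1]{DPP}, combined with the passage from affine to projective curves at the end of \cite[\S6]{DPP}. If $Z\subset\R^n$ is a real algebraic set of dimension at most one and degree at most $D$, then there are $O(D^{C_n})$ canonical curves such that every point of $Z\setminus\{0\}$ is a scalar multiple of a point on one of them. Exceptional points count as canonical curves with $k=0$.

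The operator $\M_v$ does not change when $v$ is multiplied by a nonzero scalar. So $\M_V$ is the maximum of $O(D^{C_n})$ operators satisfying \eqref{eq:weak} and \eqref{eq:Lp}. This proves the last assertion. \qed

\section{Applications}\label{sec:appl}

Both corollaries follow from the proof of Theorem~\ref{thm:hilbert}. The first also uses Chardin's bound \cite{Chardin}: on an irreducible complex variety of dimension $m$ and degree $\delta$, the polynomials of degree at most $k$ restrict to a space of dimension at most $\delta\binom{k+m}m$.

\subsection{Varieties of higher dimension}

\begin{proof}[Proof of Corollary~\ref{cor:var}]
Summing Chardin's bound over the irreducible components gives $h_V(k)\lesssim Dk^m$. Hence
\[
\frac{h_V(k)}k\lesssim\min\Bigl\{k^{n-2},\,Dk^{m-1},\,\frac Nk\Bigr\}.
\]
Using the last two entries, we bound \eqref{eq:hilbert} by two geometric series with sum $O\bigl(D^{\frac1{2m}}N^{\frac{m-1}{2m}}\bigr)$. Using the first and the last, we bound it by $O\bigl(N^{\frac{n-2}{2(n-1)}}\bigr)$. The smaller of these two quantities is $D_*^{\frac1{2m}}N^{\frac{m-1}{2m}}$.

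For the lower bound, let $B\coloneqq\lfloor(N/D_*)^{1/m}\rfloor$. Let $A\coloneqq\lfloor D_*^{1/(n-1-m)}\rfloor$ if $m<n-1$, and $A\coloneqq1$ otherwise. Then $A\leq B$. The set
\[
V\coloneqq\bigl\{(1,b/B,a/A):b\in\{1,\ldots,B\}^m,\ a\in\{1,\ldots,A\}^{n-1-m}\bigr\}
\]
lies on at most $D$ affine $m$-planes, and $N\lesssim\#V\leq N$. The tubes
\[
\{x:B\leq x_1\leq2B,\ |x-x_1v|_\infty<\tfrac12\},\qquad v\in V,
\]
are pairwise disjoint and have volume $B$. On each of them, $\M_V\ind_{[-1,1]^n}\geq1/(8B)$. Hence
\[
\|\M_V\|_{2\to2}^2\gtrsim N/B\simeq D_*^{1/m}N^{(m-1)/m}.\qedhere
\]
\end{proof}

\subsection{Directional Hilbert transforms}

\begin{proof}[Proof of Corollary~\ref{cor:HT}]
Up to normalization, the kernel $t^{-1}\ind_{|t|>1}$ differs from the conjugate Poisson kernel by a function with an integrable, even, radially decreasing majorant. Hence $\Hi_V^*f\lesssim\A_Vf+\M_Vf$. Since \eqref{eq:hilbert} was proved for $\A_V$, all the upper bounds follow.

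In the two examples used for the lower bounds, $f$ is nonnegative. At the points $x$ considered there, $f(x-tv)$ vanishes unless $0\leq t\leq2x_1$. At such points
\[
\Hi_V^*f(x)\geq\frac1{2x_1}\int_0^\infty f(x-tv)\,\d t,
\]
so the same computations give the same lower bounds.
\end{proof}

\end{document}
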